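\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\bL}{\boldsymbol{L}}
\newcommand{\by}{\boldsymbol{y}}
\newcommand{\bm}{\boldsymbol{m}}
\newcommand{\bq}{\boldsymbol{q}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cW}{\mathcal{W}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Cut and Join for Hyperbolic Surfaces]{Cut and Join for Hyperbolic Surfaces, Voronoi Cells and the KdV Hierarchy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We introduce a cut and join operation on hyperbolic surfaces, in which two shortest geodesics are slit open and reglued crosswise, and show that it is compatible with the Weil-Petersson measure. This gives two exact laws for distances on a random hyperbolic surface of any genus. First, if $k$ cusps carry horocycles of independent exponential lengths, then the vector counting the remaining cusps in their Voronoi cells is uniformly distributed. Second, the probability that two cusps have the same nearest boundary geodesic is determined by a cut and join equation. Summed over all topologies, this equation becomes the Schr\"odinger equation for the wave function. It therefore proves the KdV hierarchy for Mirzakhani's volumes without the Witten-Kontsevich theorem.
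\end{abstract}

\maketitle

\section{Introduction}

Let $V_g(\ell_1,\dots,\ell_N)$ be the Weil-Petersson volume of the moduli space of hyperbolic surfaces of genus $g$ with labelled geodesic boundaries of lengths $\ell_i\ge 0$. A boundary of length $0$ is a cusp, and unstable volumes are $0$. Mirzakhani computed these volumes by a recursion \cite{M1}, and proved by symplectic reduction \cite{M2} that
\begin{equation}\label{eq:poly}
V_g(\ell_1,\dots,\ell_N)=\sum_{d_1,\dots,d_N}
\bigl\langle e^{2\pi^2\kappa_1}\tau_{d_1}\cdots\tau_{d_N}\bigr\rangle_g
\prod_{i=1}^N\frac{\ell_i^{2d_i}}{2^{d_i}d_i!}.
\end{equation}
Mulase and Safnuk \cite{MS} identified her recursion with Virasoro constraints on
\[
G(s,t_0,t_1,\dots)=\sum_g\bigl\langle e^{s\kappa_1+\sum t_i\tau_i}\bigr\rangle_g ,
\]
and deduced from the Witten-Kontsevich theorem \cite{Wi,Ko} that $G$ solves the KdV hierarchy. They asked whether that theorem can be avoided. They also asked for a geometric link between Mirzakhani's theory and the cut and join mechanism \cite{GJ}, which underlies the proofs of Witten's conjecture by Hurwitz theory \cite{KL}.

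We show that hyperbolic surfaces have a cut and join operation of their own, and that the KdV hierarchy is its consequence. Slit a surface along two shortest geodesics running into a cusp, and glue the left bank of each slit to the right bank of the other. If the slits start on the same boundary geodesic, it is cut in two. If they start on different ones, these are joined.

Since the operation is built from shortest paths, it yields more than identities between volumes: it yields exact laws for \emph{distances}. Mirzakhani's integration formula averages a sum over all curves of a given type, whereas a distance is a minimum over curves, and exact results about distances are scarce. In genus $0$, Budd, Meeusen and Zonneveld \cite{BMZ} found the law of the difference of the distances from one cusp to two others, using a tree bijection that extends the one of Budd and Curien \cite{BC}. Our laws hold in every genus.

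The closest earlier work concerns random maps. Chapuy \cite{Ch} discovered that the Painlev\'e~I recursion of pure gravity is equivalent to the value of the second moment of the area of a Voronoi cell in a Brownian surface. He asked for a symmetry explaining this value, and conjectured that the areas of the cells of $k$ random points are uniform on the simplex. Guitter \cite{Gu} treated two points on the sphere. The analogue for continuum random trees and unicellular maps is proved in \cite{ABACFG}, by comparing Voronoi cells with intervals of the contour. We owe to these papers the idea that Voronoi cells, cyclic intervals and integrable equations are related. Slitting and regluing is also a familiar tool in bijections for planar maps \cite{Be,Lo}.

Our first result is an exact hyperbolic counterpart of Chapuy's conjecture, with no limit involved. For two cusps $c$ and $x$, let $d(c,x)$ be the distance between their horocycles of length $1$. If the horocycle at $c$ is given length $h$ instead, the signed distance becomes $d(c,x)-\log h$. Throughout the paper, $\bL=(L_1,\dots,L_n)\in\R_{\ge0}^n$ is a fixed and possibly empty list of additional boundary lengths.

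\begin{theorem}\label{thm:voronoi}
Let $g,m\ge0$ and $k\ge1$, with $2g-2+n+k+m>0$. Let $X$ be a Weil-Petersson random surface of genus $g$ with boundary lengths $\bL$ and with $k+m$ further cusps $c_1,\dots,c_k,x_1,\dots,x_m$. Let $h_1,\dots,h_k$ be standard exponential variables, independent of each other and of $X$. Assign each $x_l$ to the index $i$ that minimizes $d(c_i,x_l)-\log h_i$, and let $N_i$ be the number of cusps assigned to $i$. Then
\[
\mathbb{P}(N_1=m_1,\dots,N_k=m_k)=\binom{m+k-1}{k-1}^{-1}
\]
for all nonnegative integers with $m_1+\dots+m_k=m$.
\end{theorem}

In particular, $(N_1,\dots,N_k)/m$ tends to the uniform law on the simplex as $m\to\infty$, however $g$ and $\bL$ vary with $m$. We do not deduce Chapuy's conjecture itself, which concerns areas in a scaling limit.

Our second result concerns the cells of boundary geodesics. For $k\ge1$ and $z>0$, write $|\by|=y_1+\dots+y_k$ and put
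\begin{align*}
P_{g,k}(\bL)&=\frac1{k!}\int_{\R_+^k}V_g(\by,0,\bL)\,e^{-z|\by|}\,d\by,\\
Q_{g,k}(\bL)&=\frac1{k!}\int_{\R_+^k}V_g(\by,0,0,\bL)\,e^{-z|\by|}\,d\by .
\end{align*}
We call the $k$ boundaries of lengths $y_i$ \emph{free}. Write $Q_{g,k}=Q^{=}_{g,k}+Q^{\ne}_{g,k}$, where $Q^{=}$ is the contribution of the surfaces on which the two displayed cusps have the same nearest free boundary, and $Q^{\ne}$ is the contribution of the others. Terms with $k=0$ or $g<0$ are zero.

\begin{theorem}[Cut and join equation]\label{thm:cj}
For all $g\ge0$ and $k\ge1$,
\begin{multline}\label{eq:cj}
2zP_{g,k}(\bL)-2\delta_{k,1}V_g(0,0,\bL)
=Q^{=}_{g,k-1}(\bL)+Q^{\ne}_{g-1,k+1}(\bL)\\
+\sum_{\substack{g_1+g_2=g,\ k_1+k_2=k+1\\ I\sqcup J=\{1,\dots,n\}}}
P_{g_1,k_1}(\bL_I)\,P_{g_2,k_2}(\bL_J).
\end{multline}
\end{theorem}

By induction on $g$, this expresses every $Q^{=}_{g,k}$ and $Q^{\ne}_{g,k}$ through Mirzakhani's polynomials. Inverting the Laplace transform gives the exact probability that two cusps have the same nearest free boundary, given the total length $|\by|=L$. For a sphere with two cusps and two free boundaries, it is
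\begin{equation}\label{eq:example}
\frac{16\pi^2+3L^2}{24\pi^2+4L^2}.
\end{equation}

When \eqref{eq:cj} is summed over $g$ and $k$, the conditions ``same'' and ``different'' add up to no condition at all. What remains is the spectral problem of KdV. Write $\partial_i=\partial/\partial t_i$, and let $t+[z]$ denote the shift $t_i\mapsto t_i+(2i-1)!!\,z^{-2i-1}$.

\begin{corollary}\label{cor:kdv}
Let $u=\partial_0^2G$ and $\psi=\exp\bigl(-zt_0+G(s,t+[z])-G(s,t)\bigr)$. Then
\[
(\partial_0^2+2u)\,\psi=z^2\psi ,
\]
and $u$ satisfies all equations of the KdV hierarchy.
\end{corollary}

The statement of the corollary is known, and at $s=0$ it is Witten's conjecture. The proof is new. Its geometric inputs are \eqref{eq:poly} and the formulas of Wolpert and Penner for the Weil-Petersson form. It uses no McShane identity, Virasoro constraint, matrix integral or Hurwitz number. Algebraic cut-and-join operators for $G$ were constructed by Alexandrov \cite{Al}, but they do not involve distances.

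Two questions remain open here.
\begin{enumerate}
\item What is the law of the partition of three or more cusps according to their nearest free boundary?
\item Is there a similar operation on higher Teichm\"uller spaces that leads to the Gelfand-Dickey hierarchies?
\end{enumerate}

Section~\ref{sec:surgery} constructs the operation. Theorem~\ref{thm:voronoi} is proved in Section~\ref{sec:voronoi}, Theorem~\ref{thm:cj} in Section~\ref{sec:cj}, and Corollary~\ref{cor:kdv} in Section~\ref{sec:kdv}.

\section{Surgery along Shortest Geodesics}\label{sec:surgery}

\subsection{Notations}

Surfaces are oriented, complete and of finite area, with closed geodesic boundaries. They may be disconnected. The Weil-Petersson form is normalized by Wolpert's formula $\omega=\sum dl\wedge d\tau$ in Fenchel-Nielsen coordinates \cite{Wo}, and $\mu$ denotes the measure $\omega^d/d!$ on a moduli space of dimension $2d$.

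A \emph{decorated surface} has a set of distinguished cusps, called \emph{vertices}, with at least one in each component and with a horocycle at each. The other cusps and the boundary geodesics are called \emph{holes}.

An \emph{arc} is a simple complete geodesic with both ends at vertices. Its \emph{$\lambda$-length} is $e^{\delta/2}$, where $\delta$ is the signed distance along it between the two horocycles. We use the same letter for an arc and for its $\lambda$-length.

A \emph{ray} is a geodesic from a hole to a vertex. It starts perpendicularly if the hole has positive length, and comes out of the cusp otherwise. The \emph{length} $\rho_\alpha$ of a ray $\alpha$ is the signed distance along it from the hole to the horocycle of the vertex. If the hole is a cusp, we measure from its horocycle of length $1$. Multiplying the lengths of all horocycles at vertices by a common factor will be called \emph{rescaling}. It adds a constant to the lengths of all rays.

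For a simple ray $\alpha$, let $\hat\alpha$ be the arc homotopic to the boundary of a neighborhood of the union of $\alpha$ and its hole. It bounds a \emph{monogon} containing both. A \emph{triangulation} is a maximal family of disjoint arcs. It divides the surface into ideal triangles and monogons, with one monogon for each hole.

We shall work with isometry classes of surfaces that have a marked ray in each component. These have no automorphisms, so no orbifold factors occur.

\subsection{Coordinates}

Consider two rays of lengths $\rho,\rho'$ in the universal cover that start on the same lift of a hole, at distance $y$ from each other. The $\lambda$-length between their endpoints is
\begin{equation}\label{eq:lambda}
\lambda=\sinh(y/2)\,e^{(\rho+\rho')/2}
\qquad\text{or}\qquad
\lambda=y\,e^{(\rho+\rho')/2}.
\end{equation}
The first formula applies to a hole of positive length. The second applies to a cusp, with $y$ measured along its horocycle of length $1$.

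To see this, use the upper half plane. Horoballs based at $\xi,\xi'\in\R$ with Euclidean diameters $D,D'$ have $\lambda=|\xi-\xi'|/\sqrt{DD'}$. If the hole lifts to the imaginary axis, then $e^\rho=2\xi/D$ and $\xi'=e^y\xi$. If it is a cusp at $\infty$ with horocycle at height $1$, then $e^\rho=1/D$ and $\xi'=\xi+y$.

In particular, a simple ray $\alpha$ from a hole of length $L$ has
\begin{equation}\label{eq:loop}
\hat\alpha=\sinh(L/2)\,e^{\rho_\alpha}\quad\text{if }L>0,
\qquad
\hat\alpha=e^{\rho_\alpha}\quad\text{if }L=0.
\end{equation}

For surfaces without holes, the next lemma is Penner's theorem \cite{P1,P2}. We reduce the general case to that one.

\begin{lemma}\label{lem:penner}
Fix the lengths of the holes and a triangulation. The $\lambda$-lengths of its arcs are global coordinates on the decorated Teichm\"uller space, ranging over all positive numbers. In these coordinates the pullback of the Weil-Petersson form is
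\begin{equation}\label{eq:penner}
\omega=\pm2\sum_{T}\bigl(d\log a\wedge d\log b+d\log b\wedge d\log c+d\log c\wedge d\log a\bigr).
\end{equation}
The sum is over the triangles $T$, with sides $a,b,c$ in cyclic order, and the sign is a fixed convention. In particular, the expression does not depend on the lengths of the holes.
\end{lemma}

\begin{proof}
A decorated triangle is determined by its three $\lambda$-lengths. By \eqref{eq:loop}, a decorated monogon with a given hole length is determined by one. These numbers are arbitrary, and the pieces can be glued in exactly one way so that the horocycles match. This proves the first claim.

If a hole is a cusp, make it a vertex and add the ray of its monogon to the triangulation. This creates a self-folded triangle, whose contribution to \eqref{eq:penner} is zero.

If a hole has positive length, attach to it a fixed one-holed torus, so that a fixed point of the boundary of the torus meets the foot of the ray in the monogon. By Wolpert's formula, the Weil-Petersson form of the capped surface pulls back to $\omega$. The capped monogon has a fixed geometry, and only its horocycle varies. Hence, in a triangulation of it, all $\lambda$-lengths are constant multiples of each other, and the new triangles contribute zero. Now apply Penner's theorem.
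\end{proof}

\subsection{Two rays from one hole}\label{sec:bigon}

Let $\alpha,\beta$ be disjoint simple rays from the same hole, of length $L\ge0$. A neighborhood of the union of $\alpha$, $\beta$ and the hole has two boundary curves. They are essential, because distinct rays are not homotopic. Let $a,b$ be the corresponding arcs, which may coincide. They bound a \emph{bigon}, and $\hat\alpha$ divides it into a monogon and a triangle. Put
\[
r=\log(a/b),\qquad v=\log\bigl(\hat\alpha/\sqrt{ab}\bigr).
\]

If $L>0$, the feet of the rays divide the hole into segments of lengths $y,y'$ facing $a,b$. Then \eqref{eq:lambda} gives
\begin{equation}\label{eq:r}
e^r=\frac{\sinh(y/2)}{\sinh(y'/2)},\qquad
2\cosh r+2\cosh\frac L2=\frac{\sinh^2(L/2)}{\sinh(y/2)\sinh(y'/2)} .
\end{equation}
Together with \eqref{eq:loop}, this yields the generalized Ptolemy relation of \cite{CS},
\[
\hat\alpha\hat\beta=a^2+b^2+2ab\cosh(L/2).
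\]
For $L=0$ the same relation follows from the second formula in \eqref{eq:lambda}, with $y+y'=1$. So in both cases
\begin{equation}\label{eq:tie}
e^{\rho_\beta-\rho_\alpha}=e^{-2v}\bigl(2\cosh r+2\cosh(L/2)\bigr).
\end{equation}

Choose a triangulation containing $\hat\alpha,a,b$. Separating the triangle $(\hat\alpha,a,b)$ in \eqref{eq:penner} gives
\begin{equation}\label{eq:split}
\omega=\omega^\flat\pm2\,dv\wedge dr,
\end{equation}
where $\omega^\flat$ is the contribution of the triangles outside the bigon.

\subsection{Minimizing rays}

After rescaling, we may assume that the horocycles at the vertices are short and bound disjoint cusp neighborhoods. Let $f$ be the distance to their union, taken negative inside these neighborhoods. It is $1$-Lipschitz.

A ray is \emph{minimizing} if it has the least length among all rays from its hole. Such rays exist, and $f$ decreases along them at unit speed. For a hole of positive length, the least length is the minimum of $f$ on the hole. For a cusp, every ray along which $f$ decreases at unit speed is minimizing, because all rays from a cusp are asymptotic there.

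\begin{lemma}\label{lem:generic}
Minimizing rays are simple and pairwise disjoint. On almost every decorated surface with given hole lengths, each hole has exactly one minimizing ray.
\end{lemma}

\begin{proof}
They are simple because $f$ is strictly monotone along them. Suppose that two of them meet. Following the first up to the meeting point and the second afterwards gives a path with a corner along which $f$ decreases at unit speed. This contradicts the Lipschitz bound.

Two minimizing rays from one hole are therefore disjoint, and they satisfy \eqref{eq:tie} with left side $1$. This determines the coordinate $\hat\alpha$ in terms of $a$ and $b$. There are only countably many pairs of homotopy classes of rays.
\end{proof}

\subsection{The surgery}

An ordered pair $(\alpha,\beta)$ of distinct minimizing rays is \emph{admissible} in two cases: both start at cusps, or both start at holes of positive length and $\rho_\alpha=\rho_\beta$. In either case $f$ maps $\alpha$ and $\beta$ isometrically onto the same interval.

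Cut the surface along $\alpha$ and $\beta$. Glue the left bank of $\alpha$ to the right bank of $\beta$, forming a geodesic $\alpha'$. Glue the left bank of $\beta$ to the right bank of $\alpha$, forming $\beta'$. Both gluings match the values of $f$. We call this the \emph{surgery}.

\begin{proposition}\label{prop:surgery}
Let $(Y,\alpha',\beta')$ be obtained from $(X,\alpha,\beta)$ by the surgery.
\begin{enumerate}
\item $Y$ is a decorated surface with the same area as $X$. If $\alpha,\beta$ start at the same hole, it is cut into two holes, and otherwise their holes are joined. The total length is preserved. The same is true of the horocycles at which $\alpha,\beta$ end.
\item The function $f$ is unchanged. The pair $(\alpha',\beta')$ is admissible, and the surgery on it returns $(X,\alpha,\beta)$. The remaining minimizing rays of $X$ and of $Y$ are the same.
\item Suppose that $\alpha,\beta$ start at the same hole. Then the surgery replaces their bigon by two monogons, bounded by $a$ and by $b$, and changes nothing else. The arcs other than $\hat\alpha$ in a triangulation containing $\hat\alpha,a,b$ form a triangulation of $Y$. They keep their $\lambda$-lengths, and the form \eqref{eq:penner} of $Y$ is $\omega^\flat$.
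\end{enumerate}
\end{proposition}

\begin{proof}
(1) The gluings are isometries between geodesics. The slits meet the boundary at right angles, so the new boundary is geodesic. An end obtained by gluing ideal spikes is a complete cusp when its horocyclic arcs close up. At the vertices they do, because they are level sets of $f$.

Suppose that $\alpha,\beta$ start at cusps. Choose horocycles there that meet $\alpha$ and $\beta$ at the same value of $f$. If the two cusps coincide, one horocycle does this, since $\rho_\alpha=\rho_\beta$. These horocycles also close up after the gluing.

Finally, regluing crosswise at two points turns one oriented circle into two, and two into one.

(2) The function $f$ descends to a $1$-Lipschitz function on $Y$, whose zero set is the union of the new horocycles. In $X$, any point with $f>0$ is joined to the zero set by a path along which $f$ decreases at unit speed. By the corner argument of Lemma~\ref{lem:generic}, this path does not cross $\alpha$ or $\beta$, so it survives in $Y$. Hence $f$ is the distance function of $Y$.

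If the holes involved have positive length, the minimum of $f$ on each of them is $\rho_\alpha$, both before and after the surgery. So $\alpha',\beta'$ and all the other minimizing rays of $X$ are minimizing in $Y$. Repeating the surgery restores the original gluing, which also gives the converse.

(3) The rays divide the bigon into a piece adjacent to $a$ and a piece adjacent to $b$. Each piece is bounded by the left bank of one ray and the right bank of the other. It is therefore glued to itself and becomes a monogon. The horocycles are the zero set of $f$, so the $\lambda$-lengths do not change.
\end{proof}

\section{From the Surgery to Voronoi Cells}\label{sec:voronoi}

In the setting of Theorem~\ref{thm:voronoi}, take $c_1,\dots,c_k$ as the vertices, with horocycles of lengths $h_1,\dots,h_k$. We call the holes $x_1,\dots,x_m$ \emph{sites}. A site lies in the cell $i$ when its minimizing ray ends at $c_i$. Normalize $\mu$ to be a probability measure, and let $p_k(\bm)$ be the probability that the occupation vector $(N_1,\dots,N_k)$ equals $\bm$.

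Let $k\ge2$, $m\ge1$ and $j<k$. The \emph{wall} $W_j$ is the set of decorated surfaces together with a site $x$ and minimizing rays $\alpha,\beta$ from $x$ to $c_j,c_k$ respectively. The equation $\rho_\alpha=\rho_\beta$ determines $h_k/h_j$ as a function of the undecorated surface $X$ and the two rays. Thus $W_j$ carries the measure $d\mu(X)\,dh_1\cdots dh_{k-1}$.

For a vector $\bq$ of $k$ nonnegative integers with sum $m-1$, let $F_j(\bq)$ be the integral of $e^{-h_1-\dots-h_k}$ over the part of $W_j$ where the sites other than $x$ have occupation vector $\bq$.

\begin{lemma}\label{lem:wall}
Almost everywhere on $W_j$, the site $x$ has exactly two minimizing rays and every other site has exactly one. Moreover,
\[
F_j(\bq)=\frac{q_j+1}{m+1}\,p_{k-1}(\bq'),
\]
where $\bq'$ is obtained from $\bq$ by replacing $q_j$ with $q_j+q_k+2$ and deleting $q_k$. The probability $p_{k-1}$ refers to $k-1$ vertices and $m+1$ sites.
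\end{lemma}

\begin{proof}
Apply the surgery to $(\alpha,\beta)$. The vertices $c_j,c_k$ are joined into one, which we call $c_j$. Its horocycle has length $h_j'=h_j+h_k$. The site $x$ is cut into two sites $x',x''$, at which $\alpha',\beta'$ start. We give $x'$ the label of $x$, and $x''$ the label $m+1$.

The new surface $Y$ is connected and has the same area and number of ends as $X$. It therefore lies in the same moduli space. By Proposition~\ref{prop:surgery}, the surgery is a bijection from $W_j$ onto the set of decorated $Y$ with a site $x'\neq x''$ and minimizing rays from $x'$ and $x''$ to $c_j$.

We compare the measures. On $W_j$, equation \eqref{eq:tie} reads $e^{2v}=2\cosh r+2$, so $dv\wedge dr=0$. By \eqref{eq:split} and Proposition~\ref{prop:surgery}(3), the forms of $X$ and $Y$ agree on $W_j$. The gluing matches the horocycles at $x$, so the undecorated $Y$ depends only on the undecorated $X$ and the two rays. Hence $X\mapsto Y$ is a local symplectomorphism. The ratio $\theta=h_j/h_j'$ also depends only on $X$ and the rays, and so
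\begin{equation}\label{eq:theta}
d\mu(X)\,dh_j=\theta\;d\mu(Y)\,dh_j' .
\end{equation}
An additional minimizing ray at a site of $X$ would give a site of $Y$ with two minimizing rays. The first claim thus follows from \eqref{eq:theta} and Lemma~\ref{lem:generic}.

The old horocycle at $c_j$ is the interval of the new one that starts on the left bank of $\alpha'$ and ends at $\beta'$. Its relative length is $\theta$. The condition on the occupation vector says that $Y$ has occupation vector $\bq'$, and that the rays of exactly $q_j$ sites cross the interior of this interval.

The law of $Y$ is symmetric in its $m+1$ sites. We may therefore sum over all ordered pairs $(x',x'')$ and divide by $m+1$. This gives
\[
F_j(\bq)=\frac1{m+1}\,
\mathbb{E}\Bigl[\mathbf 1_{\{Y\text{ has occupation vector }\bq'\}}\sum_{(x',x'')}\theta\Bigr].
\]
Here the sum is over the pairs in the cell $j$ with exactly $q_j$ rays of sites between them, and the $k-1$ horocycle lengths of $Y$ are independent exponentials.

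The $q_j+q_k+2$ rays from the sites of the cell $j$ divide its horocycle into as many gaps. Each choice of $x'$ determines $x''$, and $\theta$ is then the relative length of $q_j+1$ consecutive gaps. As $x'$ varies, every gap is counted $q_j+1$ times. Hence $\sum\theta=q_j+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:voronoi}]
We use induction on $k$, with $k+m$ fixed. There is nothing to prove if $k=1$ or $m=0$. Otherwise we may relabel the vertices so that $m_k\ge1$.

Fix $X$ and $h_1,\dots,h_{k-1}$, and let $h_k$ increase from $0$ to $\infty$. The cell $k$ is initially empty. The only changes are that sites move into it, and they never leave. By Lemma~\ref{lem:wall}, for almost all of the fixed data the sites move one at a time, each move occurring at exactly one point of one wall.

The set of $h_k$ with occupation vector $\bm$ is therefore empty or an interval $(T,T')$ with $0<T<T'\le\infty$. The integral of $e^{-h_k}$ over it is $e^{-T}-e^{-T'}$. Let $\be_i$ be the standard basis vectors. The left endpoints are exactly the wall points with $\bq=\bm-\be_k$. The finite right endpoints are exactly the points of the walls $W_j$ with $\bq=\bm-\be_j$. Thus
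\[
p_k(\bm)=\sum_{j<k}F_j(\bm-\be_k)-\sum_{j<k,\ m_j\ge1}F_j(\bm-\be_j).
\]
By Lemma~\ref{lem:wall} and the induction hypothesis,
\[
p_k(\bm)=\frac{\sum_{j<k}\bigl((m_j+1)-m_j\bigr)}{m+1}\binom{m+k-1}{k-2}^{-1}
=\binom{m+k-1}{k-1}^{-1}.\qedhere
\]
\end{proof}

The four-punctured sphere with $k=m=2$ gives an independent check. Put $\Delta=d(c_1,x_1)-d(c_2,x_1)$. The isometric involution exchanging $c_1$ with $c_2$ and $x_1$ with $x_2$ shows that $d(c_1,x_2)-d(c_2,x_2)=-\Delta$. So both sites lie in the first cell exactly when $\log(h_1/h_2)>|\Delta|$. With equal horocycles this never happens, which shows that the random lengths are needed.

By \cite{BMZ}, $\Delta$ has density $\frac{2}{\pi^2}\log\coth(|w|/2)$ at $w\in\R$. The probability is therefore
\[
\frac4{\pi^2}\int_0^\infty\frac{\log\coth(w/2)}{1+e^w}\,dw
=\frac4{\pi^2}\cdot\frac{\pi^2}{12}=\frac13,
\]
as the theorem asserts.

\section{The Cut and Join Equation}\label{sec:cj}

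For $j=1,2$, let $\cX^j_{g,k}(\bL)$ be the space of connected surfaces of genus $g$ with $j$ labelled cusps, $n$ further labelled holes of lengths $\bL$, and $k$ \emph{unlabelled} free boundaries of arbitrary positive lengths. It carries the measure $d\sigma=dy_1\cdots dy_k\,d\mu$. The quantities $P_{g,k}$ and $Q_{g,k}$ are the integrals of $e^{-z|\by|}$ over $\cX^1_{g,k}$ and $\cX^2_{g,k}$. In the unstable case $(g,k,n)=(0,1,0)$ all terms of \eqref{eq:cj} vanish, so we exclude it.

A \emph{shortest ray} of one of the $j$ cusps is a ray of least length among those from a free boundary to that cusp. This notion does not depend on the decoration.

\begin{lemma}\label{lem:unique}
On $\sigma$-almost every surface, each of the $j$ cusps has exactly one shortest ray.
\end{lemma}

\begin{proof}
Make the cusp the only vertex. Its shortest rays are then minimizing. By Lemma~\ref{lem:generic}, almost surely no two of them start at the same hole. If $\alpha,\beta$ start at different free boundaries, of lengths $y_1,y_2$, then \eqref{eq:loop} gives
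\begin{equation}\label{eq:different}
e^{\rho_\beta-\rho_\alpha}=\frac{\hat\beta\,\sinh(y_1/2)}{\hat\alpha\,\sinh(y_2/2)} .
\end{equation}
Use a triangulation containing $\hat\alpha$ and $\hat\beta$. For fixed $\lambda$-lengths, the right side equals $1$ only on a null set of $\by$.
\end{proof}

\subsection{Growing a boundary}

Let $X\in\cX^1_{g,k}$, with its labelled cusp as the only vertex. Let $\alpha$ be a simple ray from a free boundary, whose length we call $y_1$. The \emph{exterior} $E$ of $\alpha$ is the complement of its monogon.

In a triangulation containing $\hat\alpha$, the exterior is described by $y_2,\dots,y_k$ and by the $\lambda$-lengths up to rescaling. By Lemma~\ref{lem:penner}, we can vary $y_1$ over $(0,\infty)$ while keeping these data fixed. This identifies the pairs $(X,\alpha)$ with the pairs $(E,y_1)$. Since \eqref{eq:penner} does not involve $y_1$, we have
\[
d\sigma=dy_1\,d\nu(E),\qquad d\nu=dy_2\cdots dy_k\,\omega^d/d!,
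\]
where $\nu$ is a measure on the space of exteriors.

\begin{lemma}\label{lem:grow}
For each $E$ there is a threshold $y_*\in[0,\infty]$ with the following properties. The ray $\alpha$ is the only shortest ray for $y_1>y_*$, and it is not shortest for $y_1<y_*$. If $0<y_*<\infty$, then at $y_1=y_*$ it is shortest and is tied with another ray. If $k\ge2$, then $y_*>0$.
\end{lemma}

\begin{proof}
Let $\beta$ be a simple ray from a free boundary that is disjoint from $\alpha$. Then $\rho_\beta-\rho_\alpha$ is given by \eqref{eq:tie} or \eqref{eq:different}, in which the $\lambda$-lengths depend only on $E$. So it has positive derivative in $y_1$. By Lemma~\ref{lem:generic}, this applies to every ray that is ever tied with $\alpha$ as a shortest ray.

When $y_1$ stays in a compact subset of $(0,\infty)$, only finitely many homotopy classes of rays have length below a given bound. Hence, if $\alpha$ is shortest at some value of $y_1$, it is the only shortest ray for slightly larger values. It remains so forever, because at a first later tie the other ray would have been shorter just before.

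Let $y_*$ be the infimum of the values at which $\alpha$ is shortest. If $0<y_*<\infty$, then $\alpha$ is shortest at $y_*$ by continuity. It is tied there, since otherwise it would also be shortest slightly earlier.

If $k\ge2$, take a ray $\beta$ from another free boundary that is disjoint from $\alpha$. By \eqref{eq:different}, it is shorter than $\alpha$ for small $y_1$.
\end{proof}

Mark each surface with its shortest ray and integrate over $y_1>y_*$. This gives
\[
zP_{g,k}=\int_{\{y_*<\infty\}}e^{-z(y_*+y_2+\dots+y_k)}\,d\nu .
\]
For $k=1$ we have $\nu\{y_*<L\}=V_g(L,0,\bL)$ for every $L>0$. Letting $L\to0$ in \eqref{eq:poly} shows that $\nu\{y_*=0\}=V_g(0,0,\bL)$. Therefore
\begin{equation}\label{eq:flux}
zP_{g,k}-\delta_{k,1}V_g(0,0,\bL)=\int_{\{0<y_*<\infty\}}e^{-z(y_*+y_2+\dots+y_k)}\,d\nu .
\end{equation}

\subsection{Surgery at a tie}

Let $\cW$ be the set of triples $(X,\alpha,\beta)$, where $X\in\cX^1_{g,k}$ and $\alpha,\beta$ are distinct shortest rays. Since $\rho_\beta-\rho_\alpha$ has positive derivative in $y_1$, the hypersurface $\rho_\alpha=\rho_\beta$ maps to the space of exteriors of $\alpha$ by a local diffeomorphism. Pulling back $\nu$ gives a measure $\nu_\alpha$ on $\cW$. Using the exterior of $\beta$ instead gives a measure $\nu_\beta$.

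Let $\cY$ be the set of triples $(Y,\alpha',\beta')$, where $Y$ has two labelled cusps, $\alpha',\beta'$ are shortest rays of the first and the second, and one of the following holds.
\begin{itemize}
\item[(a)] $Y\in\cX^2_{g,k-1}(\bL)$, and the rays start at the same free boundary.
\item[(b)] $Y\in\cX^2_{g-1,k+1}(\bL)$, and the rays start at different free boundaries.
\item[(c)] $Y\in\cX^1_{g_1,k_1}(\bL_I)\times\cX^1_{g_2,k_2}(\bL_J)$, with the indices as in \eqref{eq:cj}.
\end{itemize}
By Lemma~\ref{lem:unique}, the rays are almost surely determined by $Y$. So the integral of $e^{-z|\by|}\,d\sigma$ over $\cY$ is the right side of \eqref{eq:cj}.

\begin{proposition}\label{prop:measure}
The surgery is a bijection $\cW\to\cY$. It preserves $|\by|$ and carries $\nu_\alpha+\nu_\beta$ to $\sigma$.
\end{proposition}

\begin{proof}
For a triple in $\cW$, the common length of $\alpha$ and $\beta$ is the minimum of $f$ on the free boundaries. The surgery cuts the vertex in two and preserves $f$. So $\alpha',\beta'$ are shortest rays of the two new vertices. Every component of $Y$ contains one of these rays, and the Euler characteristic is unchanged. Hence $Y$ is of type (a) if $\alpha,\beta$ start at different free boundaries, and of type (b) or (c) otherwise.

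Conversely, given a triple in $\cY$, choose horocycles at the two cusps so that $\rho_{\alpha'}=\rho_{\beta'}$. The choice is unique up to rescaling. The common length is then the minimum of $f$ on the free boundaries. So the pair is admissible, and the surgery produces a triple in $\cW$. By Proposition~\ref{prop:surgery}, the two constructions are inverse to each other and preserve $|\by|$.

It remains to compare the measures. We omit the differentials of the lengths of the free boundaries that are not involved, since they are the same on both sides.

\emph{The cut.} Suppose that $\alpha,\beta$ start at the same free boundary, whose length $L$ is cut into $y+y'$. We use the notation of Section~\ref{sec:bigon} for $X$. By Proposition~\ref{prop:surgery}(3), the coordinates of $X$ are $v$ and the $\lambda$-lengths of $Y$ up to rescaling.

In $Y$, the arcs $a$ and $b$ are loops at different vertices. So $r$ measures the relative size of the two horocycles, and the $\lambda$-lengths of $Y$ up to rescaling amount to $r$ together with the undecorated surface $Y$. The form $\omega^\flat$ is pulled back from the Teichm\"uller space of $Y$, and its expression does not depend on $y,y'$. Hence \eqref{eq:split} gives
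\[
d\nu_\alpha=2\,dv\,dr\,d\mu(Y).
\]
On $\cW$ we have $e^{2v}=2\cosh r+2\cosh(L/2)$. Using \eqref{eq:r}, we find
\[
2\,\frac{\partial v}{\partial L}\Big|_{r}=\frac{\sinh(y/2)\sinh(y'/2)}{\sinh(L/2)},
\qquad
\frac{\partial r}{\partial y}\Big|_{L}=\frac{\sinh(L/2)}{2\sinh(y/2)\sinh(y'/2)} .
\]
The hyperbolic functions cancel, and
\[
2\,dv\,dr=\tfrac12\,dL\,dy=\tfrac12\,dy\,dy'.
\]
Thus $\nu_\alpha=\sigma/2$, and by symmetry $\nu_\beta=\sigma/2$.

\emph{The join.} Suppose that $\alpha,\beta$ start at different free boundaries, of lengths $y_1,y_2$. These are joined into one of length $L=y_1+y_2$. Now we use the notation of Section~\ref{sec:bigon} for $Y$. By Proposition~\ref{prop:surgery}(3), applied to the inverse surgery, the form of $X$ is $\omega^\flat$. Therefore
\[
d\nu_\alpha=\bigl|dy_2\wedge(\omega^\flat)^d/d!\bigr|,\qquad
d\nu_\beta=\bigl|dy_1\wedge(\omega^\flat)^d/d!\bigr| .
\]
For fixed $\lambda$-lengths of $X$, the tie condition in \eqref{eq:different} makes $y_1$ an increasing function of $y_2$. So the two measures add:
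\[
d\nu_\alpha+d\nu_\beta=\bigl|dL\wedge(\omega^\flat)^d/d!\bigr| .
\]
The form of $Y$ is $\omega^\flat\pm2\,dv\wedge dr$. By \eqref{eq:tie}, $v$ is a function of $r$ and $L$ on $\cW$, so $dL\wedge dv\wedge dr=0$. The last measure is therefore $dL\,d\mu(Y)=d\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cj}]
A third shortest ray of $X$ survives the surgery and becomes a second shortest ray of one of the cusps of $Y$. By Lemma~\ref{lem:unique} and Proposition~\ref{prop:measure}, this occurs only on a $\nu_\alpha$-null subset of $\cW$. By Lemma~\ref{lem:grow}, almost every exterior with $0<y_*<\infty$ thus comes from exactly one triple of $\cW$, and every triple arises in this way. So the right side of \eqref{eq:flux} is $\int_{\cW}e^{-z|\by|}\,d\nu_\alpha$.

Exchanging $\alpha$ and $\beta$ shows that this integral is unchanged when $\nu_\alpha$ is replaced by $\nu_\beta$. Hence
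\[
2zP_{g,k}-2\delta_{k,1}V_g(0,0,\bL)
=\int_{\cW}e^{-z|\by|}\,d(\nu_\alpha+\nu_\beta)
=\int_{\cY}e^{-z|\by|}\,d\sigma ,
\]
which is \eqref{eq:cj}.
\end{proof}

\subsection{Examples}

For $(g,k,n)=(0,1,2)$, equation \eqref{eq:cj} says that $\partial_LV_0(L,0,L_1,L_2)=L$. This agrees with $V_0(\ell_1,\dots,\ell_4)=2\pi^2+\frac12\sum\ell_i^2$, and it confirms the constant $2$ in \eqref{eq:penner}.

For $n=0$ we have
\[
P_{0,2}=\frac1{2z^2},\qquad
P_{0,3}=\frac{\pi^2}{3z^3}+\frac1{2z^5},\qquad
Q_{0,2}=\frac{\pi^2}{z^2}+\frac1{z^4}.
\]
The case $(g,k)=(0,3)$ gives
\[
Q^{=}_{0,2}=2zP_{0,3}-P_{0,2}^2=\frac{2\pi^2}{3z^2}+\frac3{4z^4},
\qquad
Q^{\ne}_{0,2}=\frac{\pi^2}{3z^2}+\frac1{4z^4}.
\]
Inverting the Laplace transform yields \eqref{eq:example}. The case $(g,k)=(1,1)$ then gives $\partial_LV_1(L,0)=\pi^2L/6+L^3/48$. This agrees with Mirzakhani's value $V_1(L,0)=(4\pi^2+L^2)(12\pi^2+L^2)/192$.

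\section{From Cut and Join to the KdV Hierarchy}\label{sec:kdv}

We recall the standard facts that we need; see \cite{Di}, and \cite[Section~1]{BDY} for this normalization. The KdV hierarchy is the system
\[
\partial_j\mathcal L=\frac1{(2j+1)!!}\bigl[(\mathcal L^{j+1/2})_+,\mathcal L\bigr],
\qquad \mathcal L=\partial_0^2+2u .
\]
It has a formal solution for any initial series $u(t_0,0,0,\dots)$. Every solution has a tau function $\tau$, with $u=\partial_0^2\log\tau$, such that $e^{-zt_0}\tau(t+[z])/\tau(t)$ is an eigenfunction of $\mathcal L$ with eigenvalue $z^2$.

\begin{proof}[Proof of Corollary~\ref{cor:kdv}]
Fix $c\ge1$ and sum \eqref{eq:cj} over the finitely many pairs with $2g+k=c$. Since $Q^{\ne}_{g,1}=0$, we have
\[
\sum_{2g+k=c}\bigl(Q^{=}_{g,k-1}+Q^{\ne}_{g-1,k+1}\bigr)=\sum_{2g+k=c-1}Q_{g,k}.
\]
The summed identity therefore involves only Mirzakhani's polynomials. All its terms are homogeneous of degree $3c+2n-5$ in $\pi$, $\bL$ and $z^{-1}$. So it remains true when $2\pi^2$ is replaced by an indeterminate $s$.

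In \eqref{eq:poly}, a cusp inserts $\tau_0$. A free boundary inserts $\sum_i(2i-1)!!\,z^{-2i-1}\tau_i$, because
\[
\int_0^\infty\frac{y^{2i}}{2^i\,i!}\,e^{-zy}\,dy=\frac{(2i-1)!!}{z^{2i+1}} .
\]
Replace each factor $L_j^{2i}/(2^ii!)$ by $t_i$, divide by $n!$, and sum over $n$ and $c$. Every monomial in $s,t,z^{-1}$ receives finitely many contributions. By Taylor's formula, the $P_{g,k}$ add up to
\[
p=\partial_0\bigl(G(s,t+[z])-G(s,t)\bigr).
\]
The $Q_{g,k}$ add up to $\partial_0p$, and the $V_g(0,0,\bL)$ add up to $u$. We obtain the Riccati equation
\begin{equation}\label{eq:riccati}
2zp-2u=\partial_0p+p^2 .
\end{equation}
Since $\partial_0\psi=(p-z)\psi$, this is the equation $(\partial_0^2+2u)\psi=z^2\psi$.

To deduce the hierarchy, write $p=\sum_{N\ge1}p_Nz^{-N}$. By \eqref{eq:riccati}, $p_1=u$ and
\[
2p_{N+1}=\partial_0p_N+\sum_{0<i<N}p_ip_{N-i}.
\]
So every $p_N$ is a universal polynomial in $u,\partial_0u,\partial_0^2u,\dots$. On the other hand, $p_{2j+1}$ equals $(2j-1)!!\,\partial_0\partial_jG$ plus a linear combination of derivatives $\partial_0\partial_{i_1}\cdots\partial_{i_l}G$ with all $i_1,\dots,i_l<j$. By induction on $j$, it follows that
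\[
\partial_0\partial_jG=R_j(u,\partial_0u,\dots),\qquad \partial_ju=\partial_0R_j,
\]
for polynomials $R_j$ that depend only on the form of \eqref{eq:riccati}.

The logarithm of any KdV tau function also satisfies \eqref{eq:riccati}. So every solution of the KdV hierarchy satisfies $\partial_ju=\partial_0R_j$ with the same $R_j$. Since its initial data are arbitrary, this equation is the $j$-th equation of the hierarchy.
\end{proof}

For example, the coefficient of $z^{-2}$ in \eqref{eq:riccati} gives $\partial_0\partial_1G=\frac12u^2+\frac1{12}\partial_0^2u$. Differentiating in $t_0$ gives the KdV equation in Witten's normalization.

\end{document}
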